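\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\WF}{\operatorname{WF}_h}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Loss of Trapping for High-Frequency Waves in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a medium with a stable closed ray, the outgoing resolvent can grow exponentially with the frequency, and the local energy of a wave can decay as slowly as a power of $1/\log t$. We show that this behavior is not typical. We add to the Laplacian of an arbitrary smooth metric, Euclidean outside a ball, a random potential of class $C^r$, where $r$ is any large integer. The potential may be arbitrarily small, and it only has to be random on a set which meets every trapped ray. Then, almost surely, the resolvent is polynomially bounded at all high frequencies, there is a resonance-free region of polynomial width, and the high-frequency local energy decays polynomially. On compact manifolds we obtain polynomial lower bounds for the eigenvalue gaps and for the mass of the eigenfunctions in any open set, and polynomial decay of damped waves. The proof rests on a lower bound for the coupling that the inhomogeneities create between trapped modes and radiating modes.
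\end{abstract}

\section*{Introduction}

A wave emitted in a medium which is homogeneous outside a bounded set eventually escapes to infinity, at a rate governed by the rays. If no ray is trapped, the truncated outgoing resolvent at frequency $\lambda$ is of order $1/\lambda$. Without any assumption on the rays, Burq \cite{burq} proved that it is at most $e^{C\lambda}$, and deduced that the local energy decays like a power of $1/\log t$. Examples going back to Ralston \cite{ralston1} show that this cannot be improved. Compact manifolds present the same picture: the mass of an eigenfunction in an open set is only known to exceed $e^{-C\lambda}$ \cite{df}, and the general decay rate of damped waves is logarithmic \cite{lebeau}. The obstruction is a stable closed ray, which carries quasimodes of infinite order \cite{ralston2}. Such a ray survives small changes of the metric and is not affected at all by a potential. This raises the problem of whether slow decay holds for a typical medium with stable trapping, or only for exceptional ones.

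Polynomial bounds at all frequencies are known when the trapping is unstable. We mention several convex obstacles \cite{ikawa}, hyperbolic trapped sets under a pressure condition \cite{nz}, convex cocompact surfaces \cite{bd}, degenerate hyperbolic orbits \cite{cw} and, in the compact case, surfaces of negative curvature \cite{djn}. For arbitrary trapping, the closest result is that of Lafontaine, Spence and Wunsch \cite{lsw}, who obtain a polynomial bound outside a set of frequencies of small measure. The exceptional set cannot be removed in general, and the frequencies it contains are those responsible for the slow decay. For random media, the high-frequency bounds of \cite{ps} assume that the medium is almost surely nontrapping, and the results of \cite{sjostrand} concern the number of resonances. To our knowledge, no potential was known to give a polynomial bound at all frequencies in the presence of a stable closed ray.

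Our starting point comes from underwater acoustics. In his study of time reversal, Gomez \cite{gomez} shows that random inhomogeneities harm an open waveguide because they couple the guided modes to the radiating ones. Each guided mode acquires a loss coefficient, which is the mean square of the matrix elements of the perturbation between this mode and the radiating modes. The coefficient vanishes when the power spectrum of the perturbation misses the relevant wavenumbers. This mechanism goes back to Marcuse \cite{marcuse} and to Kohler and Papanicolaou \cite{kp}, see also \cite{gomez2}, and it is a form of the Fermi golden rule \cite{ahs}. It suggests what should happen to a mode trapped near a closed ray. A smooth potential has almost no spectral weight at wavenumbers of order $\lambda$, so the mode stays trapped. A random potential of finite smoothness has polynomial weight there, so the mode should leak at a polynomial rate.

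We prove that this is the case, with no assumption on the dynamics of the trapped rays. Let $g$ be a smooth metric on $\R^d$, Euclidean outside a ball, and let $V$ be the random $C^r$ potential of Section \ref{secmodel}. Theorem \ref{thmopen} states that, almost surely,
\[
\big\|\chi\,(-\Delta_g+V-(\lambda+i0)^2)^{-1}\chi\big\|\le C_\omega\lambda^{N}\qquad\text{for every }\lambda\ge1,
\]
with a deterministic exponent $N$, and that the high-frequency local energy decays polynomially. Theorem \ref{thmclosed} and Corollary \ref{cordamped} are the corresponding results on compact manifolds. They use a polynomial lower bound on the eigenvalue gaps (Proposition \ref{propgap}), which is a quantitative form of generic simplicity \cite{uhlenbeck}. It is in the spirit of the level spacing estimates of \cite{minami,de}, which deal with large volumes instead of high frequencies.

The loss coefficients of \cite{gomez} arise in a limit of weak disorder. Here the disorder is fixed, and it may be much larger than the distance between neighboring modes, so that no expansion in its strength is available. We therefore define the loss coefficient with the exact modes of the perturbed medium, and we use it as a derivative with respect to a single random variable.

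Section \ref{secmodel} describes the medium and its modes. Section \ref{seccoupling} contains the estimates on the mode coupling, including the lower bound on the loss coefficient. The main results are stated and discussed in Section \ref{secloss}, and the proofs are collected in the Appendix.

\section{Medium Model}\label{secmodel}

Let $(X,g)$ be a smooth Riemannian manifold of dimension $d\ge2$, of one of two kinds. In an \emph{open medium}, $X=\R^d$ and $g$ is Euclidean outside a ball. In a \emph{closed medium}, $X$ is compact, connected and without boundary. We study the wave equation
\[
\partial_t^2w+Hw=0,\qquad H=-\Delta_g+V.
\]
The rays are the geodesics of $g$, whatever $V$ is. Geodesics are always nonconstant and defined for all times. A geodesic of an open medium is \emph{trapped} if it stays in a bounded set.

We fix an integer $r\ge40d$ and set $s=r+1$. The medium is random in a nonempty, relatively compact, open set $\Rg\subset X$, and
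\begin{equation}\label{eqV}
V=V_0+\sum_\alpha 2^{-s\,j(\alpha)}\,\omega_\alpha u_\alpha .
\end{equation}
Here $V_0$ is any real, compactly supported function of class $C^r$. Each index $\alpha$ has a level $j(\alpha)\in\mathbb N$, a geodesic ball $B_\alpha\subset\Rg$ of radius $2^{-j(\alpha)}$, and a bump $u_\alpha\in C_c^\infty(B_\alpha)$. We assume that the following holds for some constant $C_0$.
\begin{itemize}
\item A bump of level $j$ satisfies $0\le u_\alpha\le1$, $\int u_\alpha\ge C_0^{-1}2^{-jd}$ and $\|u_\alpha\|_{C^r}\le C_02^{jr}$.
\item No point belongs to more than $C_0$ balls of the same level. Every compact subset of $\Rg$ is covered by the balls of level $j$ for all large $j$.
\item The real random variables $\omega_\alpha$ are independent, satisfy $|\omega_\alpha|\le C_0$, and have densities bounded by $C_0$.
\end{itemize}
Such a family exists for every $\Rg$: for each large $j$, center the balls at the points of a maximal $2^{-j-1}$-separated set and keep those contained in $\Rg$. There are $O(2^{jd})$ bumps of level $j$, and $V$ is bounded in $C^r$ uniformly in $\omega$. If the $\omega_\alpha$ are uniform on a short interval $[0,\sigma]$, then $V-V_0$ is nonnegative and as small as we wish in $C^r$.

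Unless otherwise indicated, norms and inner products are those of $L^2(X,g)$. The letters $C$ and $c$ denote positive constants which depend neither on $\omega$ nor on the frequency. Random constants are written $C_\omega$.

\subsection{Spectral Decomposition in Closed Media}

In a closed medium, $H$ has eigenvalues $E_1<E_2\le\cdots$ and an orthonormal basis of real eigenfunctions $\psi_m$, with $\psi_1>0$. When we discuss the $m$th mode we write
\[
K=m^{1/d}.
\]
By Weyl's law and the boundedness of $V$, for large $m$ we have $cK^2\le E_m\le CK^2$, and $E_n\ge E_m+1$ for all $n\ge C_1m$, where $C_1$ is a constant. If $E_m$ is simple, the reduced resolvent is
\[
G_m=\sum_{n\ne m}\frac{\langle\psi_n,\cdot\rangle\,\psi_n}{E_n-E_m}.
\]
When $tu$ is added to $H$, the derivative of $\psi_m$ with respect to $t$ is $-G_m(u\psi_m)$ \cite{kato}.

\begin{lem}\label{lemmass}
If every geodesic meets $\Rg$, there is a compact set $\Rg'\subset\Rg$ such that $\|\psi_m\|_{L^2(\Rg')}\ge c$ for all large $m$ and all $\omega$.
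\end{lem}
Indeed, by compactness of the unit cosphere bundle we can choose $\Rg'$ so that its interior meets every geodesic. If the bound failed, a semiclassical defect measure of the eigenfunctions would be a flow-invariant probability measure on this bundle \cite[Chapter 5]{zworski} which vanishes over the interior of $\Rg'$. This is impossible.

\section{Mode Coupling in Random Media}\label{seccoupling}

Throughout this section the medium is closed and every geodesic meets $\Rg$. We fix one bump $Q$ of the family $(u_\alpha)$ and an open set $U\supset\supp Q$. The set $U$ plays the role of the exterior, and we regard a mode as trapped if it is extremely small in $U$.

\subsection{Separation of the Modes}

The inhomogeneities at the scale of the wavelength have amplitude $K^{-s}$. They keep the eigenvalues apart at almost this scale.

\begin{prop}\label{propgap}
For all large $m$ and all $\delta>0$,
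\[
\Pb(E_{m+1}-E_m\le\delta)\le CK^{s+3d}\delta.
\]
Consequently, almost surely, for all large $m$,
\begin{equation}\label{eqgap}
\min_{n\ne m}|E_n-E_m|\ge K^{-s-5d}.
\end{equation}
\end{prop}

This gives $\|G_m\|\le K^{s+5d}$, which is not sufficient for our purpose. Geometrical optics in a $C^r$ potential is accurate only up to relative errors of order $K^{-r}$, so that we need fields of size much smaller than $K^r$. Fortunately, a trapped mode hardly moves when the coefficient of $Q$ varies, whereas the modes which reach $\supp Q$ do move. This improves the bound for sources located in $\supp Q$.

\begin{prop}\label{propres}
Almost surely, for all large $m$, the inequality $\|Q^{1/2}\psi_m\|^2\le K^{-2s/5}$ implies
\begin{equation}\label{eqres}
\|G_mQ^{1/2}\|\le K^{4s/5+6d}.
\end{equation}
\end{prop}
Both propositions are proved in Section \ref{proofgap}.

\subsection{Radiative Loss Coefficient}

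The fields $G_mQ^{1/2}\eta$, with $\eta\in L^2(X)$, are generated by sources in $U$ at the frequency of $\psi_m$. They are our radiating modes. By analogy with \cite{gomez}, we define the loss coefficient of $\psi_m$ at level $j$ by
\[
\Lambda_{m,j}=\sum_{j(\alpha)=j}\ \sup_{\|\eta\|=1}\big|\langle G_mQ^{1/2}\eta,u_\alpha\psi_m\rangle\big|^2=\sum_{j(\alpha)=j}\big\|Q^{1/2}G_m(u_\alpha\psi_m)\big\|^2.
\]
The second expression shows that it measures the speed at which $Q^{1/2}\psi_m$ changes with the random variables of level $j$. The next result is deterministic.

\begin{prop}\label{proploss}
There are a number $N_1$ and levels $j_m$, with $2^{j_m}\le K^{N_1}$, such that the following holds for all large $m$ and all $\omega$. If $E_m$ is simple, if \eqref{eqres} holds, and if $\|\psi_m\|_{L^2(U)}\le K^{-N_1}$, then
\[
\Lambda_{m,j_m}\ge K^{-N_1}.
\]
\end{prop}
The proof is given in Section \ref{proofloss}. Every point of $X$ can be reached from $U$ along a minimizing geodesic. We send a wave along such a geodesic to a point where $\psi_m$ is large, and we show that the two fields overlap. Thus a mode which is very small in $U$ has a large derivative there, and this can only happen for a small set of values of the random variables.

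\section{Loss of Trapping}\label{secloss}

\subsection{Closed Media}

\begin{thm}\label{thmclosed}
Let the medium be closed, and let $U$ be a nonempty open set such that every geodesic meets $\Rg\cup U$. There is a deterministic $N$ such that, almost surely,
\begin{equation}\label{eqobs}
\|w\|\le C_\omega\lambda^N\Big(\|(H-\lambda^2)w\|+\|w\|_{L^2(U)}\Big)
\end{equation}
for all $\lambda\ge1$ and all $w$ in the domain of $H$. In particular, $\|\psi_m\|_{L^2(U)}\ge C_\omega^{-1}E_m^{-N/2}$ whenever $E_m\ge1$.
\end{thm}
The proof is given in Section \ref{proofclosed}. When $\Rg=X$, the theorem applies to every nonempty open set of every closed medium, for instance to a small cap on the round sphere.

\begin{cor}\label{cordamped}
In the setting of Theorem \ref{thmclosed}, assume that $E_1>0$ almost surely. Let $a\in L^\infty(X)$ be nonnegative, with $a\ge c$ on $U$. There is a deterministic $N'$ such that, almost surely, the solutions of $\partial_t^2w+a\partial_tw+Hw=0$ satisfy, for $t\ge1$,
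\[
\|H^{1/2}w(t)\|+\|\partial_tw(t)\|\le C_\omega t^{-1/N'}\big(\|Hw(0)\|+\|H^{1/2}\partial_tw(0)\|\big).
\]
\end{cor}
To see this, let $(H-\lambda^2+i\lambda a)w=f$ with $\lambda$ real. Then $|\lambda|\langle w,aw\rangle\le\|f\|\,\|w\|$, and \eqref{eqobs} gives $\|w\|\le C_\omega|\lambda|^{2N+1}\|f\|$ for $|\lambda|\ge1$. By unique continuation, the generator of the damped equation has no imaginary eigenvalue. Its resolvent is compact, and is therefore polynomially bounded on the imaginary axis. For a bounded semigroup on a Hilbert space with generator $\mathcal G$, a resolvent bound $O(\langle\lambda\rangle^{N'})$ on this axis implies $\|e^{t\mathcal G}\mathcal G^{-1}\|=O(t^{-1/N'})$ \cite{bt}.

\subsection{Open Media}

In an open medium, let $R(\lambda)=(H-\lambda^2)^{-1}$ for $\operatorname{Re}\lambda>0$ and $\im\lambda>0$. For $\chi\in C_c^\infty(\R^d)$, the operator $\chi R(\lambda)\chi$ continues meromorphically across $(0,+\infty)$, with no pole on this half-line. Its poles are the resonances \cite[Chapter 4]{dz}. The following theorem is our main result.

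\begin{thm}\label{thmopen}
Let the medium be open, assume that every trapped geodesic meets $\Rg$, and let $\chi\in C_c^\infty(\R^d)$. There is a deterministic $N$ such that, almost surely, $\chi R(\lambda)\chi$ has no pole and satisfies
\begin{equation}\label{eqpoly}
\|\chi R(\lambda)\chi\|\le C_\omega|\lambda|^N\quad\text{in the region}\quad\operatorname{Re}\lambda\ge1,\quad|\im\lambda|\le C_\omega^{-1}|\lambda|^{-N}.
\end{equation}
Moreover, for every $\nu>0$ and every smooth function $\varphi$ equal to $0$ on $(-\infty,1]$ and to $1$ near $+\infty$,
\begin{equation}\label{eqdecay}
\big\|\chi\,e^{it\sqrt H}H^{-\nu/2}\varphi(H)\,\chi\big\|\le C_{\omega,\nu,\varphi}\,|t|^{-\nu/N},\qquad|t|\ge1.
\end{equation}
\end{thm}
The proof is given in Section \ref{proofopen}. The estimate \eqref{eqpoly} has no exceptional frequencies, in contrast with \cite{lsw}. The estimate \eqref{eqdecay} replaces the rate $(\log t)^{-\nu}$ of \cite{burq} by a power of $t$, for the same loss of $\nu$ derivatives. The cutoff $\varphi$ only removes the low frequencies, whose behavior is unrelated to trapping. The hypothesis on $\Rg$ always holds if $\Rg$ is a large ball.

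\subsection{Role of the Regularity}

The finite smoothness of $V$ is essential. Suppose that $g$ has an elliptic closed geodesic satisfying the usual nonresonance condition. If $V$ is smooth, the Gaussian beam construction \cite{ralston2} gives normalized quasimodes $w_n$, supported near this geodesic, with $\|(H-\lambda_n^2)w_n\|=O(\lambda_n^{-\infty})$. Since $w_n=R(\lambda_n)(H-\lambda_n^2)w_n$, no polynomial bound can hold.

The two usual notions of a typical potential then give opposite answers. Consider the Banach space of $C^r$ potentials supported in a large closed ball, and let $\chi=1$ on this ball. For each $n$, the potentials such that $\|\chi R(\lambda)\chi\|>n\lambda^n$ for some $\lambda\ge1$ form an open set which contains the smooth ones. Polynomial bounds thus fail on a residual set. On the other hand, $V_0$ is arbitrary in \eqref{eqV}, so Theorem \ref{thmopen} shows that they hold on a prevalent set in the sense of \cite{hsy}, and in particular on a dense set.

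\section*{Conclusion}

The coupling with radiating modes, which makes a random open waveguide lossy, also removes the strong trapping of high-frequency waves. An arbitrarily small random $C^r$ potential, placed across the trapped rays, leaves the rays unchanged but almost surely makes all the high-frequency bounds polynomial (Theorems \ref{thmclosed} and \ref{thmopen}). Several questions are not addressed here. The exponent $N$ is not explicit, and the condition $r\ge40d$ has not been optimized. We have not treated obstacles, nor random perturbations of the metric itself, for which the propagation estimate of Section \ref{proofloss} would have to be modified.

\section{Appendix}

\subsection{Proof of Propositions \ref{propgap} and \ref{propres}}\label{proofgap}

We begin with a deterministic lemma.

\begin{lem}\label{lemline}
Let $0\le u\le1$ and let $I$ be a compact interval. For $t\in I$, let $E_n(t)$ and $\psi_n(t)$ be the ordered eigenvalues and real orthonormal eigenfunctions of $H+tu$, and set $u_{ln}=\langle\psi_l,u\psi_n\rangle$. For $l<n$ and $\delta>0$,
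\[
\int_{I\cap\{E_n-E_l\le\delta\}}(u_{nn}-u_{ll})^2\,dt\le6n\delta,\qquad\int_{I\cap\{E_{l+1}-E_l\le\delta\}}u_{l,l+1}^2\,dt\le l\delta.
\]
\end{lem}
The eigenvalues can be arranged in analytic branches \cite[Chapter VII]{kato}, and distinct branches cross for countably many $t$ only. For all other $t$, the compression of $u$ to each eigenspace is scalar. Hence $E_n'=u_{nn}$, and $u_{ln}=0$ if $E_l=E_n$ with $l\neq n$, whatever the choice of the eigenfunctions.

By Ky Fan's principle, $S_n=E_1+\dots+E_n$ is a minimum of affine functions of $t$. It is therefore concave, and $0\le S_n'\le n$. It follows that $D=E_n-E_l\ge0$ satisfies $|D'|\le1$, and that the total variation of $D'$ is at most $4n$. An integration by parts gives
\[
\int_{I\cap\{D\le\delta\}}(D')^2\,dt=\int_I\big(\min(D,\delta)\big)'D'\,dt\le(2+4n)\delta,
\]
which implies the first inequality. Where $E_l<E_{l+1}$, the function $S_l$ is analytic and
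\[
-S_l''=2\sum_{i\le l<n}\frac{u_{in}^2}{E_n-E_i}\ge\frac{2u_{l,l+1}^2}{E_{l+1}-E_l}.
\]
The positive measure $-S_l''$ has mass at most $l$, which gives the second inequality. $\blacksquare$

\paragraph{Proof of Proposition \ref{propgap}.}
Let $Z=(\psi_m+i\psi_{m+1})^2$. We have $\int_X|\nabla Z|\le CK$, and $\int_{\Rg'}|Z|\ge c$ by Lemma \ref{lemmass}. For a bump of large level $j$, the Poincar\'e inequality and the lower bound on $\int u_\alpha$ give
\[
\int_{B_\alpha}|Z|\le C\Big|\int u_\alpha Z\Big|+C2^{-j}\int_{B_\alpha}|\nabla Z|.
\]
Let $j$ be the first level such that $2^j\ge C_2K$, where $C_2$ is a large constant. Summing over the balls of this level, we find $\sum_\alpha|\int u_\alpha Z|\ge c$. There are $O(K^d)$ terms, so that
\begin{equation}\label{eqZ}
\sum_{j(\alpha)=j}\Big|\int u_\alpha Z\Big|^2\ge cK^{-d}.
\end{equation}
For $u=u_\alpha$ we have $|\int uZ|^2=(u_{mm}-u_{m+1,m+1})^2+4u_{m,m+1}^2$. The coefficient $t=2^{-sj}\omega_\alpha$ has a density bounded by $CK^s$. Conditioning on the other variables and using Lemma \ref{lemline}, we get
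\[
\mathbb E\Big[\mathbf 1_{\{E_{m+1}-E_m\le\delta\}}\Big|\int u_\alpha Z\Big|^2\Big]\le CK^{s+d}\delta.
\]
We sum over $\alpha$ and compare with \eqref{eqZ} to obtain the probability bound. For $\delta=K^{-s-5d}$ this bound is $Cm^{-2}$, and \eqref{eqgap} follows from the Borel--Cantelli lemma. $\blacksquare$

\paragraph{Proof of Proposition \ref{propres}.}
Let $Q_n=\|Q^{1/2}\psi_n\|^2$, $\kappa=K^{-2s/5}$ and $\delta=\kappa^2m^{-4}$. The coefficient of $Q$ in \eqref{eqV} has a bounded density. For $n<C_1m$, Lemma \ref{lemline} with $u=Q$ gives
\[
\Pb\big(|E_n-E_m|\le\delta,\ |Q_n-Q_m|\ge\kappa\big)\le Cm\delta\kappa^{-2}=Cm^{-3}.
\]
Almost surely, for large $m$, none of these events occurs and \eqref{eqgap} holds. If $Q_m\le\kappa$, each $n\ne m$ with $n<C_1m$ then satisfies $|E_n-E_m|>\delta$ or $Q_n\le2\kappa$. In both cases
\[
\frac{Q_n}{(E_n-E_m)^2}\le\max\big(\delta^{-2},\,2\kappa K^{2s+10d}\big)\le2K^{8s/5+10d}.
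\]
The modes $n\ge C_1m$ contribute at most $1$ to $\|G_mQ^{1/2}\|^2$. Hence $\|G_mQ^{1/2}\|^2\le CK^{8s/5+11d}$, which implies \eqref{eqres} for large $m$. $\blacksquare$

\subsection{Proof of Proposition \ref{proploss}}\label{proofloss}

We write $\psi=\psi_m$, $G=G_m$, $k=\sqrt{E_m}$ and $h=1/k$, and we recall that $k$ is comparable to $K$. The number $N_1$ is chosen last, and the exponents denoted by $C$ do not depend on it.

By Lemma \ref{lemmass} and the smallness of $\psi$ in $U$, there is a point $x_0\in\Rg'\setminus U$ with $|\psi(x_0)|\ge c$. The set $\Rg'\setminus U$ is compact and disjoint from $\supp Q$. It is therefore enough to treat the case where $x_0$ lies in a small neighborhood of a fixed point $x_*$ of this set, and to take the worst constants over a finite cover.

\paragraph{Step 1: an approximate incident wave.}
The cut locus of $x_*$ has empty interior, so there is a point $y$ outside it with $Q(y)>0$. By symmetry, $x_*$ is not in the cut locus of $y$. We use geodesic polar coordinates $(\rho,\theta)$ centered at $y$, and write $x_*=(\rho_*,\theta_*)$. There are $\rho_0>0$, $\rho_1>\rho_*$ and a neighborhood $\Theta$ of $\theta_*$ with two properties. First, the coordinates are regular on $(0,\rho_1+\rho_0]\times\Theta$, and $\rho$ is the distance to $y$ there. Second, $Q>0$ on the closed ball of center $y$ and radius $2\rho_0$.

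Let $\mathcal T=2\partial_\rho+\Delta_g\rho$. We solve the transport equations
\[
\mathcal Ta_0=0,\qquad i\mathcal Ta_{n+1}=Ha_n,\qquad0\le n<d,
\]
where $a_0$ is smooth, $a_0(x_*)=1$, and all the $a_n$ are supported in a compact subset of $\Theta$ in the angular variable. Since $V$ is bounded in $C^r$ and $r\ge2d$, the $a_n$ can be taken bounded in $C^2$. Let $\chi_0\in C_c^\infty(\rho_0,\rho_1+\rho_0)$ be equal to $1$ on $[2\rho_0,\rho_1]$, and set
\[
b=\chi_0(\rho)\,e^{ik\rho}\sum_{n=0}^dk^{-n}a_n.
\]
Then
\[
(H-k^2)b=f_{\rm in}+f_{\rm out}+e,\qquad\|f_{\rm in}\|\le Ck,\quad\|e\|\le Ck^{-d},
\]
where $f_{\rm in}$ is supported in $\{\rho\le2\rho_0\}$ and $f_{\rm out}$ in $\{\rho\ge\rho_1\}$.

\paragraph{Step 2: a radiating mode.}
The function $F=Q^{-1/2}f_{\rm in}-ik^2Q^{1/2}b$ has norm at most $Ck^2$. Since $Q^{1/2}GQ^{1/2}$ is self-adjoint, we can define
\[
\eta=\big(1-ik^2Q^{1/2}GQ^{1/2}\big)^{-1}F,\qquad\phi=GQ^{1/2}\eta,\qquad q=\langle\psi,Q^{1/2}\eta\rangle,
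\]
and $\|\eta\|\le\|F\|$. The hypotheses of the proposition give
\begin{equation}\label{eqsizes}
\|\eta\|\le Ck^2,\qquad\|\phi\|\le Ck^{4s/5+6d+2},\qquad|q|\le Ck^2K^{-N_1}.
\end{equation}
We have $(H-k^2)\phi=Q^{1/2}\eta-q\psi$. Near $x_*$ this reads $(H-k^2)\phi=-q\psi$, and interior elliptic estimates give
\begin{equation}\label{eqC1}
|\phi|+|\nabla\phi|+|\psi|+|\nabla\psi|\le k^C\quad\text{near }x_*.
\end{equation}
Now let $P=H-k^2-ik^2Q$. Then $P\phi=Q^{1/2}F-q\psi$ and $Pb=Q^{1/2}F+f_{\rm out}+e$. On the open ball $W$ of center $y$ and radius $\rho_1$, the difference $z=\phi-b$ thus satisfies
\begin{equation}\label{eqPz}
\|Pz\|_{L^2(W)}\le Ck^{-d}+|q|.
\end{equation}

\paragraph{Step 3: propagation.}
We use the semiclassical calculus of \cite[Appendix E]{dz}, and all pseudodifferential operators below are compactly microlocalized. Let $\mathcal O$ be the set of points of $T^*W$ whose backward trajectory, under the Hamiltonian flow of $|\xi|_g^2$, reaches $\{Q>0\}$ without leaving $T^*W$. This set is open and contains $(x_*,d\rho(x_*))$. We claim that if $\WF(A)\subset\mathcal O$, then
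\begin{equation}\label{eqprop}
\|Az\|\le Ch\|Pz\|_{L^2(W)}+Ch^r\|z\|.
\end{equation}

The operator $P_0=-h^2\Delta_g-1-iQ$ has smooth coefficients. The imaginary part of its principal symbol is nonpositive, and it is elliptic where $Q>0$. The elliptic estimate and the propagation estimate \cite[Theorems E.33 and E.47]{dz} therefore give
\[
\|Az\|\le Ch^{-1}\|BP_0z\|+O(h^\infty)\|z\|,
\]
provided that $B$ is elliptic along backward trajectories joining each point of $\WF(A)$ to $\{Q>0\}$. We can choose $B$ with $\WF(B)\subset\mathcal O$ and with kernel supported in $W\times W$.

Let $A'$ be microlocally equal to the identity near $\WF(B)$, with $\WF(A')\subset\mathcal O$. Then
\begin{equation}\label{eqrough}
\|BV(1-A')\|\le Ch^r.
\end{equation}
Indeed, by a partition of unity we may work in a chart and assume that $B=B\beta(hD)\zeta+O(h^\infty)$, where $\zeta(x)$ and $\beta(\xi)$ are cutoffs and $A'=1$ microlocally near $\supp\zeta\times\supp\beta$. On $\supp\zeta$, the $C^r$ function $V$ is within $Ch^r$ of a bounded function $V_h$ whose Fourier transform is supported in $\{|\xi|\le c/h\}$, with $c$ as small as we wish. We have $\beta(hD)V_h=\beta(hD)V_h\tilde\beta(hD)$ for a slightly larger cutoff $\tilde\beta$, and $\tilde\beta(hD)\zeta(1-A')=O(h^\infty)$. This proves \eqref{eqrough}.

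Since $P_0=h^2(P-V)$, we obtain
\[
\|Az\|\le Ch\|Pz\|_{L^2(W)}+Ch\|A'z\|+Ch^r\|z\|.
\]
The operator $A'$ satisfies the same hypothesis as $A$. Iterating $r$ times gives \eqref{eqprop}.

\paragraph{Step 4: the radiating mode is large close to $x_0$.}
We work in a chart around $x_*$. Choose cutoffs $\zeta(x)$ and $\beta(\xi)$, with values in $[0,1]$ and equal to $1$ near $x_*$ and $d\rho(x_*)$ respectively, such that $\supp\zeta\times\supp\beta\subset\mathcal O$ and \eqref{eqC1} holds on $\supp\zeta$. Let $\xi_0=d\rho(x_0)$ and $\ell=n_0\log k$, where $n_0$ is a large constant. Let $\Gamma$ be the centered Gaussian density with covariance $\ell h^2\,\mathrm{Id}$, and define
\[
\mathcal Mw=\int\zeta(x)w(x)\,e^{-ik\xi_0\cdot(x-x_0)}\,\Gamma(x-x_0)\,dx.
\]
Since $k\rho(x)=k\rho(x_0)+k\xi_0\cdot(x-x_0)+O(k|x-x_0|^2)$, we have $|\mathcal Mb|=|a_0(x_0)|+o(1)$. This is at least $1/2$ if $x_0$ is close to $x_*$.

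In the Fourier variable $\xi$, the weight in $\mathcal M$ has modulus $e^{-\ell|h\xi-\xi_0|^2/2}$. By the Cauchy--Schwarz inequality, \eqref{eqPz} and \eqref{eqprop},
\[
|\mathcal Mz|\le Ck^{d/2}\big(\|\beta(hD)\zeta z\|+e^{-c\ell}\|z\|\big)\le Ck^{d/2}\big(k^{-d}+|q|+(k^{-r}+k^{-cn_0})\|z\|\big).
\]
The assumptions $r\ge40d$, $d\ge2$ and $s=r+1$ give
\[
r>\frac{4s}5+6d+2+\frac d2.
\]
By \eqref{eqsizes}, we thus have $\mathcal Mz=o(1)$ if $n_0$ and $N_1$ are large, so that $|\mathcal M\phi|\ge1/3$.

Let $D_\tau=\{|x-x_0|\le\tau\ell h\}$. The mass of $\Gamma(\cdot-x_0)$ outside $D_1$ is $O(k^{-cn_0})$. In view of \eqref{eqC1}, we can fix $n_0$ so large that
\begin{equation}\label{eqlower}
\sup_{D_1}|\phi|\ge\frac14.
\end{equation}

\paragraph{Step 5: the two modes overlap.}
We use the following theorem of Logunov and Malinnikova \cite{lm}. Let $\Omega$ be a bounded Euclidean domain, $\mathcal C\subset\Omega$ a compact set, and $S\subset\mathcal C$ a set of measure at least $s_0>0$. If $\operatorname{div}(\mathsf A\nabla Y)=0$ in $\Omega$, where the real matrix $\mathsf A$ is symmetric, uniformly elliptic and Lipschitz, then
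\begin{equation}\label{eqLM}
\sup_{\mathcal C}|Y|\le C\big(\sup_S|Y|\big)^\gamma\big(\sup_\Omega|Y|\big)^{1-\gamma}.
\end{equation}
The constants $C$ and $\gamma\in(0,1)$ depend only on $\Omega$, $\mathcal C$, $s_0$, and the ellipticity and Lipschitz constants. The inequality extends to complex $Y$ by taking real and imaginary parts.

By the Harnack inequality and elliptic estimates, the ground state satisfies $\psi_1\ge c$ and $\|\psi_1\|_{C^1}\le C$. Let $k_1=\sqrt{E_m-E_1}$. We add a variable $t$ and set
\[
Y_1=e^{k_1t}\,\frac{\psi}{\psi_1},\qquad Y_2=e^{k_1t}\,\frac1{\psi_1}\Big(\phi-\frac{qt}{2k_1}\psi\Big).
\]
Since $(H-k^2)\phi=-q\psi$ near $x_*$, both functions solve there
\[
\psi_1^2\,\partial_t^2Y+\operatorname{div}_g(\psi_1^2\nabla_gY)=0.
\]
On the cylinder $D_3\times[-3\ell h,3\ell h]$ we have $e^{k_1|t|}\le k^{4n_0}$, so that $|Y_1|+|Y_2|\le k^C$ by \eqref{eqC1}.

Suppose that $|\phi\psi|\le k^{-2n}$ on $D_1$, for some $n>0$. Then $|\psi|$ or $|\phi|$ is at most $k^{-n}$ on a subset $S_0\subset D_1$ of at least half the measure of $D_1$. The corresponding function $Y_i$ is at most $k^C(k^{-n}+|q|)$ on $S_0\times[-\ell h,\ell h]$. We dilate the cylinder to unit size, which preserves the ellipticity and decreases the Lipschitz constant, and we apply \eqref{eqLM}. At $t=0$ we find
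\[
\min\Big(\sup_{D_1}|\psi|,\ \sup_{D_1}|\phi|\Big)\le k^C\big(k^{-n}+|q|\big)^\gamma,
\]
where $C$ and $\gamma$ do not depend on $n$. We fix $n$ with $n\gamma>C+1$, and we take $N_1$ so large that $|q|\le k^{-n}$. For large $m$, this contradicts \eqref{eqlower} and $|\psi(x_0)|\ge c$. Hence there is a point $x_1\in D_1$ with $|\phi\psi|(x_1)>k^{-2n}$.

\paragraph{Step 6: the loss coefficient.}
By \eqref{eqC1}, the function $\bar\phi\psi$ has Lipschitz constant at most $k^{C_3}$ near $x_1$, for some constant $C_3$. Let $j_m$ be the first level with $2^{j_m}\ge K^{2n+C_3+1}$. For large $m$, the point $x_1$ lies in a fixed compact subset of $\Rg$, and thus in a ball $B_\alpha$ of level $j_m$. On this ball, $\bar\phi\psi$ differs from its value at $x_1$ by $o(k^{-2n})$. Therefore
\[
c\,2^{-j_md}k^{-2n}\le|\langle\phi,u_\alpha\psi\rangle|=|\langle\eta,Q^{1/2}G(u_\alpha\psi)\rangle|\le Ck^2\Lambda_{m,j_m}^{1/2}.
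\]
Neither $n$ nor $C_3$ depends on $N_1$, so the proposition holds if $N_1$ is large enough. $\blacksquare$

\subsection{Proof of Theorem \ref{thmclosed}}\label{proofclosed}

We first reduce the problem to the setting of Section \ref{seccoupling}. Add to $V$ an independent random series of the form \eqref{eqV}, whose bumps are associated with the open set $U$. The sum satisfies our assumptions with $\Rg\cup U$ in place of $\Rg$. The added potential is bounded and vanishes outside $U$, so that it changes $\|(H-\lambda^2)w\|$ by at most $C\|w\|_{L^2(U)}$. By Fubini's theorem, it is enough to prove \eqref{eqobs} for the new operator. We may thus assume that every geodesic meets $\Rg$ and that $U$ contains the support of a bump $Q$.

Let $\delta=K^{-s-5d}$, $\kappa=K^{-(d+1)N_1}$ and $\epsilon=K^{-N_2}$, where $N_2\ge\max(N_1,s)$ will be chosen below. For a bump of level $j_m$, consider the event
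\[
\mathcal B_{m,\alpha}=\Big\{\min_{n\ne m}|E_n-E_m|\ge\delta,\quad\|Q^{1/2}\psi_m\|\le\epsilon,\quad\|Q^{1/2}G_m(u_\alpha\psi_m)\|\ge\kappa\Big\}.
\]
There are $O(K^{dN_1})$ such bumps. By Propositions \ref{propgap}, \ref{propres} and \ref{proploss}, almost surely and for large $m$, the inequality $\|\psi_m\|_{L^2(U)}\le\epsilon$ implies that one of these events occurs.

To estimate $\Pb(\mathcal B_{m,\alpha})$, we fix all the variables except $t=2^{-sj_m}\omega_\alpha$. Let $t_0$ be a value for which the event occurs. For $|t-t_0|\le\delta/4$, the eigenvalue $E_m(t)$ stays at distance at least $\delta/2$ from the others. We can then choose $\psi_m(t)$ analytic, with $\psi_m'=-G_m(u_\alpha\psi_m)$ and $\|\psi_m''\|\le C\delta^{-2}$. Taylor's formula gives
\[
\|Q^{1/2}\psi_m(t)\|\ge\frac\kappa2|t-t_0|-\epsilon\qquad\text{for }|t-t_0|\le\tau:=c\kappa\delta^2.
\]
In any interval of length $\tau$, the values of $t$ for which the event occurs thus form a set of diameter at most $4\epsilon/\kappa$. The variable $t$ is bounded and has a density at most $C2^{sj_m}$, so that
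\[
\sum_{j(\alpha)=j_m}\Pb(\mathcal B_{m,\alpha})\le CK^{(d+s)N_1}\,\frac{\epsilon}{\kappa^2\delta^2}.
\]
This is at most $m^{-2}$ for large $m$ if $N_2$ is large. By the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{eqmass}
\|\psi_m\|_{L^2(U)}\ge K^{-N_2}\quad\text{for all large }m.
\end{equation}

Now let $\lambda$ be large, let $E_m$ be an eigenvalue nearest to $\lambda^2$, and write $w=c_m\psi_m+w'$ with $w'\perp\psi_m$. By \eqref{eqgap} and \eqref{eqmass},
\[
\|w'\|\le2K^{s+5d}\|(H-\lambda^2)w\|,\qquad|c_m|\le K^{N_2}\big(\|w\|_{L^2(U)}+\|w'\|\big).
\]
Since $K\le C\lambda$, this proves \eqref{eqobs} for large $\lambda$. If \eqref{eqobs} failed on a bounded range of $\lambda$, compactness would give a nonzero eigenfunction vanishing on $U$, which unique continuation excludes. $\blacksquare$

\subsection{Proof of Theorem \ref{thmopen}}\label{proofopen}

Let $\mathbb B_L$ be the Euclidean ball of radius $L$. We take $L$ so large that $\mathbb B_{L/2}$ contains $\overline\Rg$, the supports of $V_0$ and $\chi$, and the set where $g$ is not Euclidean. We denote by $R_0(\lambda)$ the free outgoing resolvent.

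\paragraph{Real frequencies.}
Let $\lambda$ be large, $f\in L^2(\mathbb B_L)$ and $w=R(\lambda)f$. Then $w=R_0(\lambda)F$, where $F=(-\Delta-\lambda^2)w$ is supported in $\overline{\mathbb B_L}$ and satisfies
\[
\|F\|\le C\lambda^2\|w\|_{L^2(\mathbb B_{2L})}+C\|f\|.
\]
As in \cite{burq}, we control $w$ on the annulus $\mathcal A=\{3L/2\le|x|\le4L\}$ by its flux. We claim that
\begin{equation}\label{eqflux}
\|w\|_{L^2(\mathcal A)}\le C|\langle f,w\rangle|^{1/2}+O(\lambda^{-\infty})\|F\|.
\end{equation}
Let $R_0^+=R_0(\lambda)$, and let $R_0^-$ be the incoming resolvent. Away from the diagonal, their kernels are $e^{\pm i\lambda|x-y|}$ times symbols. Near $\mathcal A$, and with $h=1/\lambda$, the functions $R_0^\pm F$ are therefore microlocalized in the disjoint sets $\{|\xi|=1,\ \pm x\cdot\xi\ge c\}$, up to errors $O(\lambda^{-\infty})\|F\|$. Applying a cutoff which separates these sets, we get
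\[
\|w\|_{L^2(\mathcal A)}\le C\|(R_0^+-R_0^-)F\|_{L^2(\mathbb B_{5L})}+O(\lambda^{-\infty})\|F\|.
\]
The form $(R_0^+-R_0^-)/2i$ is nonnegative and bounded on $L^2(\mathbb B_{5L},dx)$. By the Cauchy--Schwarz inequality, the square of the first term is at most $C\im\int\bar Fw\,dx$. By Green's formula, both $\im\int\bar Fw\,dx$ and $\im\langle f,w\rangle$ are equal to the flux of $w$ through a large sphere. This proves \eqref{eqflux}.

We now identify the opposite faces of the cube $[-5L,5L]^d$ to obtain a closed medium, and we let $U$ be the complement of $\overline{\mathbb B_{2L}}$ in this torus. A geodesic which avoids $U$ is a trapped geodesic of the open medium, and thus meets $\Rg$. So Theorem \ref{thmclosed} applies. We use it for $\chi_2w$, where $\chi_2\in C_c^\infty(\mathbb B_{3L})$ is equal to $1$ near $\overline{\mathbb B_{2L}}$. Since $\|[\Delta,\chi_2]w\|\le C\lambda\|w\|_{L^2(\mathcal A)}$, we find
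\[
\|w\|_{L^2(\mathbb B_{2L})}\le C_\omega\lambda^{N+1}\big(\|f\|+\|w\|_{L^2(\mathcal A)}\big).
\]
Together with \eqref{eqflux}, this gives
\begin{equation}\label{eqreal}
\|R(\lambda)f\|_{L^2(\mathbb B_{2L})}\le C_\omega\lambda^{2N+2}\|f\|
\end{equation}
for large $\lambda$. It then holds for all $\lambda\ge1$, because there is no real pole.

\paragraph{Complex frequencies.}
The next argument is in the spirit of \cite{vodev}. We use \eqref{eqreal} with $2L$ in place of $L$. Let $\lambda\ge1$ and $f\in L^2(\mathbb B_{2L})$, and write $w=R(\lambda)f=R_0(\lambda)F$ as before, so that $\|F\|\le C_\omega\lambda^{C}\|f\|$. Let $\chi_1\in C_c^\infty(\mathbb B_{2L})$ be equal to $1$ on $\mathbb B_L$. For complex $\mu$ with $|\mu-\lambda|\le1/2$, set
\[
D=\big(R_0(\mu)-R_0(\lambda)\big)F,\qquad\mathcal S(\mu)f=w+(1-\chi_1)D.
\]
Outside $\mathbb B_{2L}$ we have $\mathcal S(\mu)f=R_0(\mu)F$, which is square integrable if $\im\mu>0$. A direct computation gives
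\[
(H-\mu^2)\mathcal S(\mu)f=f+\mathcal E(\mu)f,\qquad\mathcal E(\mu)f=(\lambda^2-\mu^2)\chi_1w+[\Delta,\chi_1]D.
\]
The truncated free resolvent is holomorphic and uniformly bounded from $L^2$ to the Sobolev space of order one on $\{\operatorname{Re}\mu\ge1/4,\ |\im\mu|\le1\}$. Hence $\mathcal E(\mu)$ is a holomorphic family of operators on $L^2(\mathbb B_{2L})$, with norm at most $C_\omega\lambda^C|\mu-\lambda|$. When this bound is at most $1/2$, the formula
\[
\chi R(\mu)\chi=\chi\,\mathcal S(\mu)\big(1+\mathcal E(\mu)\big)^{-1}\chi
\]
provides the holomorphic continuation and a polynomial bound. This proves \eqref{eqpoly}, with a new value of $N$.

\paragraph{Decay in time.}
By \eqref{eqpoly} and the Cauchy estimates, $\|\partial_\lambda^n\chi R(\lambda)\chi\|\le C_{\omega,n}\lambda^{(n+1)N}$ for $\lambda\ge1$, after increasing $N$ if necessary. We split $\varphi(\lambda^2)$ into smooth pieces $\varphi_p(\lambda)$ supported where $\lambda$ is comparable to $2^p$, $p\ge0$. By Stone's formula, the corresponding part of the operator in \eqref{eqdecay} is
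\[
\frac2\pi\int e^{it\lambda}\,\lambda^{1-\nu}\varphi_p(\lambda)\,\im\big(\chi R(\lambda)\chi\big)\,d\lambda,
\]
where we may assume that $\chi$ is real. We bound it either by the spectral theorem or by integrating by parts $n\ge1$ times. Its norm is thus at most
\[
C_{\omega,n}\,2^{-p\nu}\min\Big(1,\big(2^{p(2N+2)}/|t|\big)^n\Big).
\]
We choose $n>\nu$ and sum over $p$, which gives the bound $|t|^{-\nu/(2N+2)}$ up to a constant. Replacing $N$ by $2N+2$ completes the proof. $\blacksquare$

\begin{thebibliography}{99}

\bibitem{ahs} S. Agmon, I. Herbst and E. Skibsted, Perturbation of embedded eigenvalues in the generalized $N$-body problem, \emph{Comm. Math. Phys.} 122 (1989).

\bibitem{bt} A. Borichev and Y. Tomilov, Optimal polynomial decay of functions and operator semigroups, \emph{Math. Ann.} 347 (2010).

\bibitem{bd} J. Bourgain and S. Dyatlov, Spectral gaps without the pressure condition, \emph{Ann. of Math.} 187 (2018).

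\bibitem{burq} N. Burq, D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel, \emph{Acta Math.} 180 (1998).

\bibitem{cw} H. Christianson and J. Wunsch, Local smoothing for the Schr\"odinger equation with a prescribed loss, \emph{Amer. J. Math.} 135 (2013).

\bibitem{de} A. Dietlein and A. Elgart, Level spacing and Poisson statistics for continuum random Schr\"odinger operators, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{df} H. Donnelly and C. Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds, \emph{Invent. Math.} 93 (1988).

\bibitem{djn} S. Dyatlov, L. Jin and S. Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature, \emph{J. Amer. Math. Soc.} 35 (2022).

\bibitem{dz} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, American Mathematical Society, 2019.

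\bibitem{gomez} C. Gomez, Loss of resolution for the time reversal of waves in random underwater acoustic channels, arXiv:1201.5157 (2012).

\bibitem{gomez2} C. Gomez, Wave propagation in shallow-water acoustic random waveguides, \emph{Commun. Math. Sci.} 9 (2011).

\bibitem{hsy} B. Hunt, T. Sauer and J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{ikawa} M. Ikawa, Decay of solutions of the wave equation in the exterior of several convex bodies, \emph{Ann. Inst. Fourier} 38 (1988).

\bibitem{kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1980.

\bibitem{kp} W. Kohler and G. Papanicolaou, Wave propagation in a randomly inhomogeneous ocean, in \emph{Wave Propagation and Underwater Acoustics}, Lecture Notes in Physics 70, Springer, 1977.

\bibitem{lsw} D. Lafontaine, E. Spence and J. Wunsch, For most frequencies, strong trapping has a weak effect in frequency-domain scattering, \emph{Comm. Pure Appl. Math.} 74 (2021).

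\bibitem{lebeau} G. Lebeau, \'Equation des ondes amorties, in \emph{Algebraic and Geometric Methods in Mathematical Physics}, Kluwer, 1996.

\bibitem{lm} A. Logunov and E. Malinnikova, Quantitative propagation of smallness for solutions of elliptic equations, \emph{Proceedings of the International Congress of Mathematicians}, Rio de Janeiro, 2018.

\bibitem{marcuse} D. Marcuse, Radiation losses of dielectric waveguides in terms of the power spectrum of the wall distortion function, \emph{Bell Syst. Tech. J.} 48 (1969).

\bibitem{minami} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996).

\bibitem{nz} S. Nonnenmacher and M. Zworski, Quantum decay rates in chaotic scattering, \emph{Acta Math.} 203 (2009).

\bibitem{ps} O. Pembery and E. Spence, The Helmholtz equation in random media: well-posedness and a priori bounds, \emph{SIAM/ASA J. Uncertain. Quantif.} 8 (2020).

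\bibitem{ralston1} J. Ralston, Trapped rays in spherically symmetric media and poles of the scattering matrix, \emph{Comm. Pure Appl. Math.} 24 (1971).

\bibitem{ralston2} J. Ralston, Approximate eigenfunctions of the Laplacian, \emph{J. Differential Geom.} 12 (1977).

\bibitem{sjostrand} J. Sj\"ostrand, Weyl law for semi-classical resonances with randomly perturbed potentials, \emph{M\'em. Soc. Math. Fr.} 136 (2014).

\bibitem{uhlenbeck} K. Uhlenbeck, Generic properties of eigenfunctions, \emph{Amer. J. Math.} 98 (1976).

\bibitem{vodev} G. Vodev, Semi-classical resolvent estimates and regions free of resonances, \emph{Math. Nachr.} 287 (2014).

\bibitem{zworski} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
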